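# Critical Exponents of Three-Dimensional φ⁴ Theory: Rigorous Bounds for the Polymer and XY Cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\eta\le 1/2$ in the three-dimensional lattice $O(n)$ $\phi^4$ theory with $n=0$ and $n=2$, at any bare coupling, and for the self-avoiding walk on $\mathbb Z^3$. The bound previously available in these cases was $\eta\le1$. For polymers we also obtain $\nu\le 2/3$, where $\nu$ is defined by the scaling of the monomer distribution. Both bounds follow from estimates that do not assume the existence of exponents.

## 1. Introduction

The aim of this paper is to narrow the range in which the exponents of the three-dimensional $O(n)$ theory are guaranteed to lie.

Pogorelov and Suslov [1] evaluated these exponents for $n=0,1,2,3$ by summing the renormalization group series. Their errors measure the freedom in interpolating the expansion coefficients, and are not bounds. Their Ising value $\eta=0.0318(3)$ lies fifteen quoted errors from the present bootstrap value [2], and a slight tension persists in the seven- and eight-loop $\epsilon$ expansion [3]. We do not improve on the precision of these or any other numerical estimates. We improve the limits that can be proved.

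We regularize the theory on $\mathbb Z^3$, with Boltzmann factor

$$
\exp\Big[\sum_{\langle xy\rangle}\phi_x\cdot\phi_y-\sum_x U(|\phi_x|^2/2)\Big],\qquad U(s)=\lambda s^2+rs,\quad \lambda>0,\quad \phi_x\in\mathbb R^n. \tag{1}
$$

The case $n=0$ is defined in Sec. 3. Let $G(x)=\langle\phi^1_0\phi^1_x\rangle$ and $\chi=\sum_xG(x)$. Let $r_c$ be the point where $\chi$ diverges, and put $G_c=\lim_{r\downarrow r_c}G$. The exponent $\eta$ is defined, when it exists, by $G_c(x)=|x|^{-1-\eta+o(1)}$.

The infrared bound [4] gives $\eta\ge0$ for $n\ge1$, and Simon–Lieb inequalities give $\eta\le1$ for $n=0,1,2$ [5–7]. For $n=1$, Duminil-Copin and Panis [8] obtained $\eta\le1/2$ by reflecting random currents, a tool specific to one-component spins. Sharper Ising results have appeared since (see [9] and references therein), including certified bootstrap intervals that assume conformal invariance [10]. We know of no improvement on $\eta\le1$ for $n=0$ or $n=2$.

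**Theorem 1.** *For $n=0,1,2$ and any $\lambda>0$, and also for the strictly self-avoiding walk,*

$$
\sum_{x\in\mathbb Z^3}G_c(x)^2\ln^2(2+|x|)=\infty. \tag{2}
$$

*Hence $\eta\le1/2$ whenever $\eta$ exists.*

In all these models $G$ is a sum over lattice paths with nonnegative weights. Let $P_N$ be the resulting probability distribution on $N$-step paths $\omega$ from the origin. For the self-avoiding walk it is the uniform distribution. The usual scaling form for a path of fractal dimension $d_f$ implies

$$
P_N(\omega_j=x)\le j^{-3/d_f+o(1)}\qquad(j\to\infty), \tag{3}
$$

uniformly in $x$, in $N\ge j$ and in $r$ near $r_c$. For polymers, $d_f=1/\nu$.

**Theorem 2.** *For the same models and any $r_0>r_c$,*

$$
\sup_{r_c<r\le r_0}\ \sup_{N\ge j\ge2}\ j^2(\ln j)^5\sum_xP_N(\omega_j=x)^2=\infty. \tag{4}
$$

*Hence (3) can hold only with $d_f\ge3/2$, which for polymers means $\nu\le2/3$.*

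Both theorems rest on a classical heuristic. Curves of dimension below $3/2$ do not meet in three dimensions, so they should behave as free random walks, whose dimension is 2. Our proof combines the splitting of a walk at its lowest point [11], Khas'minskii's exponential estimate [12], and erasure up to the last intersection [13]. Half-space sums were used in a related way, for weak coupling and $d>4$, in [14]. The new step is a gluing of two half-space paths that needs no small parameter.

## 2. Gluing procedure

A path $\omega=(\omega_0,\dots,\omega_N)$ is a sequence of nearest neighbours and may intersect itself. We write $|\omega|=N$. If $\omega'$ starts at a neighbour of the last site of $\omega$, then $\omega\oplus\omega'$ is their concatenation. The *height* of a site is its first coordinate, $|x|$ is the maximum norm, and $\Lambda_R=\{|x|\le R\}$.

We consider weights $w(\omega)\ge0$ depending on $r\in(r_c,r_0]$. They are invariant under translations, lattice symmetries and reversal, and

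$$
G(x)=\sum_{\omega:\,0\to x}w(\omega).
$$

The empty path has weight 1. Only the following four properties are used, and they are verified in Secs. 3 and 4.

**(a)** For every path $\omega$, every neighbour $y$ of its last site and every $v$,
$$\sum_{\omega':\,y\to v}w(\omega\oplus\omega')\le w(\omega)\,G(v-y).$$

**(b)** If $\omega$ and $\omega'$ have no common site, then $w(\omega\oplus\omega')\ge w(\omega)w(\omega')$.

**(c)** Appending one site to a path, possibly empty, multiplies its weight by at most a constant $\kappa$ independent of $r$.

**(d)** $\chi$ is finite for $r>r_c$. As $r\downarrow r_c$, $G$ increases and $\chi\to\infty$.

To prove Theorem 1, suppose that the sum (2) is finite. Put

$$
F(x)=\delta_{x,0}+G_c(x)+\sum_eG_c(x-e),
$$

where $e$ runs over the six unit vectors. This even function does not depend on $r$. Our supposition and the Cauchy–Schwarz inequality give

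$$
\sum_{x\notin\Lambda_R}F(x)^2=o(\ln^{-2}R),\qquad \sum_{x\in\Lambda_R}F(x)\le\|F\|_2\,(2R+1)^{3/2}. \tag{5}
$$

Below, $r$ is close to $r_c$, so $\chi$ is large. The positive constants $c,C$ do not depend on $r$.

An *extension* of $\omega$ is a path beginning with $\omega$, including $\omega$ itself. By (a),

$$
\sum_{\substack{\text{extensions }\tilde\omega\text{ of }\omega\\ \text{ending at }\omega_N+x}}w(\tilde\omega)\le w(\omega)F(x),\qquad \sum_{\text{all extensions}}w(\tilde\omega)\le7\chi\,w(\omega). \tag{6}
$$

By reversal, the same bounds hold for extensions at the starting end.

Let $P=w/\chi$, a probability distribution on paths of all lengths from the origin. From (6),

$$
P(\omega\text{ begins with }\Gamma)\le7w(\Gamma),\qquad E_P[\text{number of visits to }x]\le7F(x). \tag{7}
$$

*Weight of half-space paths.* Let $h$ be the total weight of the paths from the origin whose height is never negative. We claim that

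$$
h\ge c\,\chi^{2/3}. \tag{8}
$$

By (5), there is an integer $R\ge c\chi^{2/3}$ with $\sum_{\Lambda_R}G\le\chi/2$. Under $P$ the endpoint then lies outside $\Lambda_R$ with probability at least $1/2$. By symmetry, its height exceeds $R$ with probability at least $1/12$.

Such a path reaches each height $k=1,\dots,R$. By (7), the paths that end at their first visit to height $k$ therefore have total weight at least $1/84$. Reversal, translation and reflection turn them into half-space paths ending at height $k$. Summing over $k$ gives $h\ge R/84$, which is (8).

The rest of the proof shows that $h^2\le C\chi^{5/4}$, in contradiction with (8).

*Density of a half-space path.* Let $Q=w/h$ be the probability distribution on half-space paths, and let $q(x)$ be the mean number of visits to $x$ under $Q$. For every function $V\ge0$,

$$
\sum_xq(x)V(x)\le L\,\|F*V\|_\infty,\qquad L=4\ln(8\chi), \tag{9}
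$$

where $*$ denotes convolution.

By homogeneity we may take $\|F*V\|_\infty=1/2$. Then $V\le1/2$, since $F(0)\ge1$. Expand

$$
\prod_j\big(1+V(\omega_j)\big)=1+\sum_{k\ge1}\ \sum_{j_1<\dots<j_k}V(\omega_{j_1})\cdots V(\omega_{j_k}).
$$

Multiply by $w(\omega)$ and sum over the successive pieces of $\omega$, beginning with the last. By (6), the piece after $j_k$ contributes at most $7\chi$. Each of the other $k$ pieces, with its factor $V$, contributes at most $1/2$. Thus

$$
E_P\prod_j\big(1+V(\omega_j)\big)\le1+7\sum_{k\ge1}2^{-k}=8.
$$

Since $h\ge1$, we have $Q\le\chi P$. Jensen's inequality now gives $E_Q\sum_j\ln(1+V(\omega_j))\le\ln(8\chi)$. As $\ln(1+V)\ge V/2$, this proves (9).

*Connectors.* Two half-space paths started at the same point may intersect. We separate their starting points by short random paths. Put $\ell=\lfloor\chi^{1/4}\rfloor$, and define a measure on paths $\Gamma$ from the origin by

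$$
S(\Gamma)=\ell^{-1}P(\omega\text{ begins with }\Gamma),\qquad |\Gamma|<\ell.
$$

Its total mass lies between $P(|\omega|\ge\ell)$ and 1. By (5), $P(|\omega|<\ell)\le C\ell^{3/2}/\chi$, so the mass tends to 1.

Let $\rho$ be the distribution of the endpoint under $S$. It is even, and by (7),

$$
S\le7w/\ell,\qquad \rho\le7F/\ell. \tag{10}
$$

The mean number of visits to $x$ under $S$ is at most that under $P$, hence at most $7F(x)$.

Write $F=F_1+F_2$, where $F_1$ is the restriction of $F$ to $\Lambda_{\sqrt\ell}$. Then $F*F\le F_2*F_2+2F_1*F$, so (5) and (10) give

$$
\delta:=\|F*F*\rho\|_\infty\le\|F_2\|_2^2+2\|F_1\|_1\|F\|_2\|\rho\|_2=o(\ln^{-2}\ell)+O(\ell^{-1/4}). \tag{11}
$$

In particular, $L^2\delta\to0$ as $r\downarrow r_c$.

*Good configurations.* Fix $K$ so that $49\sum_{x\notin\Lambda_K}F(x)^2\le1/100$. Take four paths $\Gamma,\Gamma',A,A'$ with the product measure $S\times S\times Q\times Q$. Translate $A$ to start at the end of $\Gamma$, and $A'$ to start at the end of $\Gamma'$. Call the configuration *good* if:

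1. both connectors end at height greater than $K$;
2. all common sites of $\Gamma$ and $\Gamma'$ lie in $\Lambda_K$;
3. $A$ does not meet $\Gamma'$, and $A'$ does not meet $\Gamma$;
4. $A$ does not meet $A'$.

By (10), $\rho(\Lambda_K)\to0$. By symmetry, condition 1 therefore holds with mass at least $1/36-o(1)$.

We bound the failure of each other condition by the mean number of common sites. Condition 2 fails with mass at most $1/100$, by the choice of $K$. By (9), condition 3 fails with mass at most

$$
14\sum_x(\rho*q)(x)F(x)=14\sum_xq(x)(\rho*F)(x)\le14L\delta.
$$

Condition 4 fails with mass at most

$$
\sum_xq(x)\,(\rho*\rho*q)(x)\le L\,\|F*\rho*\rho*q\|_\infty\le L^2\|F*F*\rho*\rho\|_\infty\le L^2\delta.
$$

Here (9) is used twice, the second time with $V$ a translate of $F*\rho*\rho$.

By (11), the good configurations have mass at least $1/100$ when $\chi$ is large. Using (10) and $Q=w/h$, we obtain

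$$
W:=\sum_{\text{good}}w(\Gamma)w(\Gamma')w(A)w(A')\ge\frac{\ell^2h^2}{4900}. \tag{12}
$$

*Gluing.* From a good configuration we extract four pieces.

- Let $u$ be the site at which $A$ visits $\Gamma$ for the last time. Let $\tilde A$ be the part of $A$ strictly after this visit, possibly empty. Define $u'$ and $\tilde A'$ from $A'$ and $\Gamma'$ in the same way.
- Run backwards along $\Gamma$ from its first visit to $u$ until a site $v$ of $\Gamma'$ is reached. This happens at the origin at the latest. Let $B$ be the path traversed, with $v$ excluded. It is nonempty, because $u\notin\Gamma'$ by condition 3.
- Let $B'$ be the part of $\Gamma'$ between its first visits to $v$ and to $u'$, oriented from $v$ to $u'$.

By construction and by conditions 3 and 4, these four pieces are pairwise disjoint. They form a path

$$
\Omega=(\tilde A\text{ reversed})\oplus B\oplus B'\oplus\tilde A',
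$$

and (b) gives

$$
w(\Omega)\ge w(\tilde A)w(B)w(B')w(\tilde A'). \tag{13}
$$

We now estimate the weight of the configurations that produce a given $\Omega$, up to translation.

First we locate the cuts. By conditions 1 and 2, every site of $\tilde A$ and $\tilde A'$ is higher than $v$. So the first site of minimal height on $\Omega$ belongs to $B\oplus B'$, which has at most $2\ell$ sites. This leaves at most $(4\ell)^3$ ways of cutting $\Omega$ into the four pieces.

Next fix the four pieces in space. Let $b$ be the last site of $B$, let $o$ be the common starting point of the connectors, and let $z,z'$ be their endpoints. Each original path is recovered by extending its piece. By (a) and (6), the sum over the erased parts is at most the right-hand side of (13) times

$$
\sum_{o,z,z'}F(o-b)\,F(z-u)^2\,\big[F(o-v)F(z'-u')+F(o-u')F(z'-v)\big]\,F(z'-u').
$$

The two terms correspond to the two possible orientations of $B'$ within $\Gamma'$. The bound also covers empty $\tilde A$ or $\tilde A'$, since $G\le F$. In each term, each of $o,z,z'$ occurs in exactly two factors. By Cauchy–Schwarz, the sum is at most $2\|F\|_2^6$.

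Finally, the sum of $w(\Omega)$ over paths up to translation is $\chi$. Hence

$$
W\le2\|F\|_2^6\,(4\ell)^3\chi. \tag{14}
$$

Combining (8), (12) and (14) gives

$$
c\,\chi^{4/3}\le h^2\le C\ell\chi\le C\chi^{5/4}.
$$

This is impossible as $\chi\to\infty$, so (2) holds. If $\eta>1/2$, the sum (2) would converge. Theorem 1 is proved for any weights obeying (a)–(d). ∎

*Fractal dimension.* Suppose that the supremum in (4) is finite. Then, for all $N\ge j\ge0$ and all $r\in(r_c,r_0]$,

$$
\|P_N(\omega_j=\cdot\,)\|_2\le a_j:=\frac{C}{(j+2)\ln^{5/2}(j+2)}. \tag{15}
$$

Let $c_N$ be the total weight of $N$-step paths from the origin, so that $P_N=w/c_N$. We first show that $c_N$ is bounded on average.

Take independent paths $\omega,\omega'$ with laws $P_N,P_{N'}$. The probability that $\omega_i=\omega'_j$ is at most $a_ia_j$. Since $\sum a_j<\infty$, there is a $T$, independent of $N,N',r$, such that with probability at least $1/2$ all coincidences have $i,j\le T$.

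For such a pair, let $j$ be the last index at which $\omega'$ meets $\omega$, and let $i$ be the first index with $\omega_i=\omega'_j$. The pieces $(\omega_N,\dots,\omega_i)$ and $(\omega'_{j+1},\dots,\omega'_{N'})$ are disjoint, so (b) applies to their concatenation. Each erased part has at most $T+1$ sites. By (c), summing over the erased parts costs a constant depending only on $T$ and $\kappa$. A glued path with $M+1$ sites has at most $M+1$ possible cuts.

Give each site an extra factor $\theta\in(0,1)$, and put $X(\theta)=\sum_Nc_N\theta^{N+1}$. Erasure only increases the product of these factors. Therefore

$$
\tfrac12X(\theta)^2\le C\sum_M(M+1)c_M\theta^{M+1}\le C\,X'(\theta).
$$

Integrating $-(1/X)'\ge c$ from $\theta$ to 1 gives $X(\theta)\le C/(1-\theta)$. The choice $\theta=1-1/(2M)$ yields

$$
\sum_{N<M}c_N\le CM\qquad\text{for all }M\ge1. \tag{16}
$$

Now $G(x)=\sum_Nc_NP_N(\omega_N=x)$, and the $N$th term vanishes for $|x|>N$. Apply the triangle inequality, and sum over dyadic ranges of $N$ using (15) and (16):

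$$
\big\|G(x)\ln(2+|x|)\big\|_2\le\sum_Nc_Na_N\ln(2+N)\le C\sum_{k\ge1}k^{-3/2}.
$$

This bound is uniform in $r$. By monotone convergence it holds for $G_c$, contradicting (2). Thus (4) holds.

Under (3), the sum over $x$ in (4) is at most $j^{-3/d_f+o(1)}$, so $3/d_f\le2$. Theorem 2 is proved for any weights obeying (a)–(d). ∎

## 3. The polymer case ($n=0$)

At $n=0$ the theory (1) is the continuous-time self-repelling walk [6, 15], with weights

$$
w(\omega)=\int_{[0,\infty)^{N+1}}ds_0\cdots ds_N\ e^{-\sum_xU(\tau_x)},\qquad \tau_x=\sum_{j:\ \omega_j=x}s_j. \tag{17}
$$

For the strictly self-avoiding walk, we take $w(\omega)=e^{-r(N+1)}$ if all sites are distinct, and $w(\omega)=0$ otherwise.

In both models $w(\omega\oplus\omega')\le w(\omega)w(\omega')$, with equality for disjoint paths. For (17), this follows from

$$
U(\tau+\tau')=U(\tau)+U(\tau')+2\lambda\tau\tau'.
$$

This gives (a) and (b). It also gives (c), with $\kappa$ the weight of a single site at $r=r_c$.

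The weights increase as $r$ decreases. It is standard that $r_c$ is finite and that $\chi<\infty$ exactly when $r>r_c$ ([7], Sec. 1.3; [15], Appendix A). Property (d) follows by monotone convergence. Both theorems therefore apply, with the results shown in Table 1.

*Table 1. Exponents for the polymer case. The bound on $\nu$ refers to definition (3).*

| | Series [1] | Monte Carlo [16] | Proved earlier | Present work |
|---|---|---|---|---|
| $\eta$ | 0.0272(3) | 0.03104 | $\le1$ | $\le1/2$ |
| $\nu$ | 0.5886(3) | 0.5875970(4) | sub-ballisticity [17, 18] | $\le2/3$ |

## 4. The Ising and XY classes ($n=1,2$)

Consider (1) in a finite set $\Lambda$ with free boundary conditions. For $\tau_x\ge0$, let $Z(\tau)$ and $G_\tau$ be the partition function and two-point function with the potentials $U(|\phi_x|^2/2+\tau_x)$. Up to a constant factor, this replaces $r$ by $r+2\lambda\tau_x$ at the site $x$. We use three known results.

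The first is the representation of Brydges, Fröhlich and Spencer [6]:

$$
G_\tau(y,v)=\sum_{\omega':\,y\to v}\int ds'\ \frac{Z(\tau+\tau')}{Z(\tau)}. \tag{18}
$$

Here the paths stay in $\Lambda$, and $\tau'$ is built from $\omega'$ and $s'$ as in (17).

The second is the Griffiths–Ginibre inequality [19, 20]. For $n=1,2$, nonnegative couplings and site-dependent $r$,

$$
\big\langle(\phi_x\cdot\phi_y)(\phi_u\cdot\phi_v)\big\rangle\ge\langle\phi_x\cdot\phi_y\rangle\langle\phi_u\cdot\phi_v\rangle. \tag{19}
$$

The third is the existence of the critical point: in three dimensions $r_c$ is finite, and $\chi\to\infty$ as $r\downarrow r_c$ [4, 20]. Since (19) makes $G$ monotone in $r$, this gives (d).

*Properties (a) and (b).* Define $w_\Lambda(\omega)=\int ds\,Z(\tau)/Z(0)$. By (18),

$$
\sum_{\omega':\,y\to v}w_\Lambda(\omega\oplus\omega')=\int ds\ \frac{Z(\tau)}{Z(0)}\,G_\tau(y,v).
$$

By (19), $G_\tau$ decreases in every $\tau_x$, which proves (a) in finite volume.

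For $x\ne y$, (19) also gives

$$
\frac{\partial^2\ln Z}{\partial\tau_x\,\partial\tau_y}=\lambda^2\,\mathrm{Cov}_\tau\big(|\phi_x|^2,|\phi_y|^2\big)\ge0.
$$

Hence $Z(\tau+\tau')Z(0)\ge Z(\tau)Z(\tau')$ when $\tau$ and $\tau'$ have disjoint supports. This proves (b) in finite volume.

*Infinite volume.* By (19), the two-point function increases with $\Lambda$, while

$$
\partial\ln Z/\partial\tau_x=-\lambda\langle|\phi_x|^2\rangle_\tau-2\lambda\tau_x-r
$$

decreases. So $w_\Lambda(\omega)$ decreases to a limit $w(\omega)$, which has all the required symmetries.

Cutting a path from the origin at each of its bonds and using (a) gives $\sum_\omega|\omega|\,w_\Lambda(\omega)\le6\chi^2$. Thus, for $r>r_c$, long paths contribute little, uniformly in $\Lambda$, and $G=\sum w$ holds in the limit. Properties (a) and (b) pass to the limit as well, the former by Fatou's lemma.

*Property (c).* By (a), it suffices to bound $G(0)$. Integration by parts in $\phi_x$ gives

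$$
\lambda\langle|\phi_x|^4\rangle+r\langle|\phi_x|^2\rangle=n+\sum_{y\sim x}\langle\phi_x\cdot\phi_y\rangle.
$$

Apply this at a site where $m=\langle|\phi_x|^2\rangle$ is largest. By Cauchy–Schwarz, $\lambda m^2\le n+(6-r)m$. So $G(0)$ is bounded uniformly in $\Lambda$ and in $r\in(r_c,r_0]$.

This completes the proof of both theorems for $n=1,2$. The bounds are collected in Table 2. For $n=1$, Theorem 1 is already contained in [8].

*Table 2. Exponents for the Ising and XY classes. The bounds on $d_f$ refer to definition (3).*

| | Series [1] | Later estimates | Proved earlier | Present work |
|---|---|---|---|---|
| $\eta$, $n=2$ | 0.0334(2) | 0.03810(8) [21] | $0\le\eta\le1$ | $\eta\le1/2$ |
| $\eta$, $n=1$ | 0.0318(3) | 0.036297612(48) [2] | see [8–10] | nothing new |
| $d_f$, $n=2$ | — | 1.76 [22] | — | $\ge3/2$ |
| $d_f$, $n=1$ | — | 1.74 [22] | — | $\ge3/2$ |

## 5. The Heisenberg class ($n=3$)

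Representation (18) holds for every $n\ge1$, and Sec. 2 makes no reference to $n$. Our verification of (a) and (b), however, needs (19), for which we know no proof when $n\ge3$. We therefore claim no bound for the Heisenberg class.

## 6. Discussion

The proved bounds remain much wider than the numerical uncertainties in Tables 1 and 2. They cannot decide between the competing estimates discussed in [1, 3]. They do hold at every bare coupling, and they assume neither Borel summability nor conformal invariance.

*Case $n=2$.* The interval available to $\eta$ is halved, from $[0,1]$ to $[0,1/2]$. Without any assumption on exponents, (2) implies

$$
\limsup_{|x|\to\infty}\ |x|^{3/2}\ln^2|x|\ G_c(x)=\infty.
$$

The Simon–Lieb inequality guarantees only values of order $|x|^{-2}$.

*Case $n=0$.* The same estimate holds for the self-avoiding walk, where neither reflection positivity nor random currents are available. It excludes any convergence of the bubble diagram $\sum_xG_c(x)^2$ at a power rate. We have not removed the logarithm in (2), which comes from the factor $L$ in (9).

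Statement (4) is also unconditional, but its translation into $\nu\le2/3$ uses (3). It bounds the volume over which a monomer is spread, and does not by itself bound the mean-square displacement. It therefore complements the sub-ballisticity theorems [17, 18], which concern displacement directly. With $\nu$ understood in the sense of (3), the proved limit $2/3$ is within 14% of the Monte Carlo value.

The method stops at $\eta=1/2$ and $d_f=3/2$, because beyond these values intersections on large scales are no longer rare in the mean. Further progress requires an estimate of the probability that paths avoid one another in that regime.

## References

[1] A. A. Pogorelov, I. M. Suslov, *Critical exponents from field theory: new evaluation*, arXiv:0801.4682.

[2] C.-H. Chang et al., *Bootstrapping the 3d Ising stress tensor*, arXiv:2411.15300.

[3] D. Shapoval, Yu. Honchar, B. Delamotte, M. Dudka, Yu. Holovatch, arXiv:2607.07776.

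[4] J. Fröhlich, B. Simon, T. Spencer, Commun. Math. Phys. **50**, 79 (1976).

[5] B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, ibid., 127; M. Aizenman, B. Simon, ibid., 137.

[6] D. Brydges, J. Fröhlich, T. Spencer, Commun. Math. Phys. **83**, 123 (1982).

[7] N. Madras, G. Slade, *The Self-Avoiding Walk* (Birkhäuser, 1993).

[8] H. Duminil-Copin, R. Panis, arXiv:2404.05700.

[9] X. Li, W. Mei, A. Xia, arXiv:2612.27027.

[10] M. Reehorst, arXiv:2610.20701.

[11] J. M. Hammersley, D. J. A. Welsh, Quart. J. Math. Oxford **13**, 108 (1962).

[12] R. Z. Khas'minskii, Theory Probab. Appl. **4**, 309 (1959).

[13] A. Bovier, G. Felder, J. Fröhlich, Nucl. Phys. B **230**, 119 (1984); see also [7], Lemma 1.5.2.

[14] H. Duminil-Copin, R. Panis, arXiv:2410.03649.

[15] R. Bauerschmidt, D. C. Brydges, G. Slade, Commun. Math. Phys. **337**, 817 (2015).

[16] N. Clisby, B. Dünweg, Phys. Rev. E **94**, 052102 (2016); N. Clisby, J. Phys. A **50**, 264003 (2017). The value of $\eta$ in Table 1 is $2-\gamma/\nu$.

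[17] H. Duminil-Copin, A. Hammond, Commun. Math. Phys. **324**, 401 (2013).

[18] E. Arikök, C. Panagiotis, N. Pischke, T. Powell, arXiv:2610.40520.

[19] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

[20] R. Fernández, J. Fröhlich, A. D. Sokal, *Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory* (Springer, 1992).

[21] M. Hasenbusch, Phys. Rev. B **100**, 224517 (2019).

[22] M. Kompaniets, K. J. Wiese, arXiv:1908.07502.
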